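# Finite-time blow-up for the three-dimensional Oldroyd-B equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the unforced Oldroyd-B equations on $\mathbb R^3$ whose stress and velocity gradient blow up in finite time. The initial conformation tensor is Hölder continuous, uniformly positive definite, and equal to the identity outside a ball. The equations are locally well posed in this class. The result holds for every relaxation rate, with or without inertia. The velocity stays bounded, so the singularity is purely elastic.

## 1. Introduction

The Oldroyd-B equations for the velocity $u$ and the conformation tensor $\sigma$ are

$$
\begin{aligned}
&\mathrm{Re}\,(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla\wp=\operatorname{div}\sigma,\qquad \operatorname{div}u=0,\\
&\partial_t\sigma+u\cdot\nabla\sigma=(\nabla u)\sigma+\sigma(\nabla u)^T-r(\sigma-I).
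\end{aligned}\tag{OB}
$$

Here $(\nabla u)_{ab}=\partial_bu_a$, $(\operatorname{div}\sigma)_a=\partial_b\sigma_{ab}$, and $r\ge0$ is the relaxation rate. By scaling we may assume $0\le \mathrm{Re}\le1$. The case $\mathrm{Re}=0$ is creeping flow. For $r=0$ and $\sigma=FF^T$ one obtains the Hookean viscoelastic system, in which $\partial_tF+u\cdot\nabla F=(\nabla u)F$.

### Previous results

Small solutions are global: see [4, 5] for $r>0$, and [14, 18] for $r=0$ under structural constraints on $F$. Zhu removed those constraints for incompressible and compressible fluids [23, 24]. Recent extensions include [1, 21]. With stress diffusion, the two-dimensional problem is globally regular [6].

For (OB) itself, large-data regularity has remained open, even in creeping flow. There are continuation criteria [4, 13, 15], ill-posedness results in borderline spaces [11, 17], and explicit singular solutions of infinite energy [22].

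For Navier–Stokes, blow-up with a smooth force was obtained in 2026 [19, 16], and unforced blow-up has been announced by Alpöge and Buckmaster (see [20]). Those singularities are inertial and involve no polymer stress. To my knowledge, no finite-energy singularity was known for (OB) with positive definite $\sigma$.

We use the local theory of Constantin [3] and Constantin–La [7]. For $0<\alpha<1$ and $1<q<\infty$, data with $\sigma_0-I\in C^\alpha\cap L^q$, and divergence-free $u_0\in C^{1,\alpha}\cap W^{1,q}$ when $\mathrm{Re}>0$, have a unique local solution bounded in these spaces. This is needed only to identify our solution as the unique one.

### The result

**Theorem.** There are $\alpha\in(0,1)$ and $\beta>1$ with the following property. Let $r\ge0$ and $0\le\mathrm{Re}\le1$, and let $T>0$ be sufficiently small. There are a symmetric matrix field $\sigma_0$ with
$$\sigma_0\ge\tfrac12I,\qquad \sigma_0-I\in C_c^\alpha(\mathbb R^3),$$
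and a solution of (OB) on $[0,T)$ with $\sigma(0)=\sigma_0$, and with $u(0)=0$ if $\mathrm{Re}>0$, such that:

1. $\nabla u$ and $\sigma-I$ are bounded in $C^\alpha$ on compact subintervals of $[0,T)$, and in $L^2$ on $[0,T)$. The velocity is bounded. If $\mathrm{Re}>0$, then $u\in L^\infty(0,T;L^2)$.
2. $|\nabla u|+|\sigma-I|\le C\,(T-t+|x|^{1/\beta})^{-1}$.
3. For some $c>0$ and all $t$ near $T$,
$$|\nabla u(t,0)|\ge\frac c{T-t},\qquad \|\sigma(t)\|_{L^\infty}\ge\frac c{T-t}.$$

Taking $r=0$ and $F_0=\sigma_0^{1/2}$ gives blow-up for the incompressible Hookean system without structural constraints, which is system (1.2) of [24]. The exponent $\alpha$ is small. The theorem does not address $C^\infty$ data, two dimensions, or compressible fluids.

### The mechanism

Nested shells of fibres under tension each produce a small strain at the origin. Together they stretch the smaller shells and sustain a strain of size $(T-t)^{-1}$.

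Such shells cannot simply be placed in continuous positive definite data. They would be small perturbations of a constant stress, which is stretched just as much and resists the motion.

We therefore let the strain compress the three coordinate axes in turn. This keeps the constant part of the stress much smaller than $(T-t)^{-1}$. At each change of axis, a small ripple in $\sigma_0$ drives a shear wave that wrinkles the material. Later stretching amplifies the wrinkles far more than the constant part. Their mean stress forms the next generation of shells.

The slow radial variable and the leading-order formula for the strain follow ideas of Elgindi [10] and Kiselev–Šverák [12]. Nested regions appear in Córdoba–Martínez-Zoroa–Zheng [8]. Producing a mean stress from oscillations is familiar from convex integration [9] and is also used in [19].

## 2. Notation and a linear estimate

Until the last paragraph of the proof, $0<\mathrm{Re}\le1$. The pointwise estimates are uniform in $\mathrm{Re}$.

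We choose parameters in this order: large absolute constants $A$ and $M$; a small $\eta$; an angular cutoff $\psi$; a small $v_*$; a large $\beta$; a small $T$. Only $T$ depends on $r$. Put
$$\gamma=\frac1{8M^2},\qquad\kappa=\frac12+\gamma,\qquad\alpha=\frac\gamma{8\beta},\qquad\text{with }\ \eta\ll\gamma^2 .$$

In the proof, $C$ and $O(\cdot)$ involve absolute constants. The symbols $\lesssim$ and $\asymp$ allow dependence on $M,\eta,\psi$. We write $o(1)$ for a quantity made uniformly small by the choice of $\beta$ and then $T$.

Let $\tau=T-t$, $s=\log(1/\tau)$ and $s_0=\log(1/T)$. Times $t',t_n,\dots$ correspond to $s',s_n,\dots$. Since $T$ is chosen last, powers of $s$ and constants depending on earlier parameters can be absorbed in $e^{\eta s}$ for $s\ge s_0/2$.

A field is *equivariant* if it is invariant, as a vector or tensor field, under the three coordinate reflections.

With $\bar R=T^{\beta/2}$, set
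$$
\rho(x)=\begin{cases}|x|^{1/\beta},&|x|\le\bar R,\\ T^{1/2}(|x|/\bar R)^{5/2},&|x|\ge\bar R,\end{cases}
\qquad z=\tau+\rho,\qquad v=\rho/z .
$$
We call $\xi=\log(1/\rho(x))$ the *level* of $x$. Our weights are
$$
W_1=\frac{v^{3\gamma/2}}{\beta z},\qquad
W_2=\frac{v^{\gamma+\gamma^2}\rho^{\gamma^2}}z,\qquad
\Omega=\frac{v^{3\gamma/4}}z\big(\beta^{-1/2}+\beta\rho^{\gamma^2}\big).
$$
Each weight $W$ is nondecreasing in $t$, satisfies $|\partial\log W/\partial\log\rho|\le1$, and decreases in $|x|$ beyond $\bar R$.

Define
$$
d(x,y)=\begin{cases}(|x-y|/|x|)^\eta,&|x-y|\le|x|/2,\\ (|x|/|y|)^{5/2}+(|y|/|x|)^{1/2},&\text{otherwise},\end{cases}
$$
$$
[f](x)=\sup_{0<|x-y|\le|x|/2}\frac{|f(x)-f(y)|}{d(x,y)} .
$$
If $[f]\le W$, chaining through dyadic annuli gives $|f(x)-f(y)|\lesssim W(t,x)\,d(x,y)$ for all $y$.

Let $\mathbb P$ be the Leray projection and
$$\mathcal Sf(t)=\int_0^{t/\mathrm{Re}}e^{\theta\Delta}\mathbb P\operatorname{div}f(t-\mathrm{Re}\,\theta)\,d\theta .$$
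This solves the unsteady Stokes system with force $\operatorname{div}f$ and zero initial data. The kernel $K(\theta,y)$ of $\nabla e^{\theta\Delta}\mathbb P\operatorname{div}$ is even in $y$ and satisfies the standard bounds
$$|\nabla^iK|\le C(\sqrt\theta+|y|)^{-5-i},\qquad i=0,1.$$
For $y\ne0$, $\bar K(y)=\int_0^\infty K\,d\theta$ is the steady Stokes kernel, homogeneous of degree $-3$.

**Lemma 1.** Let $W\in\{W_1,W_2\}$, and let $f$ be bounded in $L^2\cap L^\infty$ on compact time intervals. Suppose that for almost every $t$ and each $x\neq0$ there is a bounded divergence-free matrix field $Q$ with
$$|f(t,y)-Q(y)|\le W(t,x)\,d(x,y)\quad\text{for all }y .$$
Then $[\nabla\mathcal Sf]\lesssim W$, and $\nabla \mathcal Sf\to0$ at spatial infinity. If also $|f|\le W$, then
$$
\Big|\nabla\mathcal Sf(t,x)-\int_0^{t/\mathrm{Re}}\!\!\int_{|y|>|x|}K(\theta,y)f(t-\mathrm{Re}\,\theta,y)\,dy\,d\theta\Big|\lesssim W(t,x).\tag{2.1}
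$$

*Proof.* Put $R=|x|$ and $W=W(t,x)$. Since $K*Q=0$, for $t'\le t$ and $i=0,1$ we have
$$
|\nabla^iK(\theta)*f(t')(x)|\lesssim W\theta^{-1-i/2}\begin{cases}(\sqrt\theta/R)^\eta,&\theta\le R^2,\\(\sqrt\theta/R)^{1/2},&\theta\ge R^2.\end{cases}
$$
To estimate $\nabla\mathcal Sf(x)-\nabla\mathcal Sf(y)$, use $i=0$ for $\theta\le|x-y|^2$ and $i=1$ for larger $\theta$. This gives the seminorm bound. It follows that $\nabla\mathcal Sf$ has a limit at infinity, which vanishes because $\mathcal Sf\in L^2$.

In (2.1), the range $\theta\le R^2$ contributes $\lesssim W$ to each term. For $\theta\ge R^2$, the region $|y|\le R$ contributes $\lesssim WR^3\theta^{-5/2}$. On $|y|>R$, replacing $K(\theta,x-y)$ by $K(\theta,y)$ costs $\lesssim WR^{1/2}\theta^{-5/4}$. Both bounds integrate to $\lesssim W$. ∎

## 3. The prescribed strain

Index the axes modulo $3$. For $n\in\mathbb Z$ put $s_n=M^ns_0$ and
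$$J_n=I-3e_n\otimes e_n,\qquad D^0(s)=\kappa J_n\quad(s_n\le s<s_{n+1}).$$
Every diagonal entry satisfies
$$\int_{s'}^sD^0_l\le(\tfrac12-\gamma)s\qquad(0\le s'\le s).\tag{3.1}$$
Indeed, during $[0,s]$ the axis $e_l$ is compressed for a total time $m\ge s/(2M^2)=4\gamma s$, and the integral is at most $\kappa(s-m)$.

We smooth $D^0$ as follows. Let $D=\kappa J_0$ for $s\le s_0$. For $s\ge s_0$ let $D=D^0$, except on the intervals $[s_n-2\sqrt{s_0},\,s_n-\sqrt{s_0}]$, $n\ge1$. On these, $D$ follows a rescaled fixed smooth parametrization of the polygon
$$\kappa J_{n-1}\to\tfrac23J_{n-1}\to\tfrac23J_n\to\kappa J_n .$$
Then $D$ is diagonal and trace free, and $\frac23\le|D|\le\frac43$. Its first three derivatives are $O(s_0^{-1/2})$, and $\int_{s_0}^s|D-D^0|\le\eta s$. For $n\ge0$,

$$D_{n-1}\text{ is a largest entry of }D\text{ and lies in }[\kappa,\tfrac23]\quad\text{on }[s_n-1,\tfrac23s_{n+2}].\tag{3.2}$$

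For $n=0$ this also holds at all earlier $s$.

**Lemma 2.** Let $D=D(s)$ and $f=n-1$ be as in (3.2). Put $\mu=2(1-D_f)/\operatorname{tr}D^2$. Let $\Theta$ be the multiple of $\prod_l|y_l|^{-\mu D_l}$ with $\int_{S^2}\Theta=8\pi/(\mu^2D_f)$. Then $\Theta$ is homogeneous of degree zero, and
$$\int_{S^2}\bar K(\omega)[e_f\otimes e_f]\,\Theta(\omega)\,d\omega=D.\tag{3.3}$$

*Proof.* Either $\operatorname{tr}D^2=6D_f^2$, or $D_f=\frac23$ and $\operatorname{tr}D^2\ge\frac23$. Hence $b_l:=-\mu D_l\ge-\frac23$ and $C^{-1}\le\mu\le C$. In particular the profiles are uniformly integrable on $S^2$. Also $\sum b_l=0$.

The integral in (3.3) is diagonal by symmetry, and trace free. Since $\Delta^{-2}$ has kernel $-|y|/8\pi$, for $l\ne f$ the $(l,l)$ entry of $\bar K[e_f\otimes e_f]$ is
$$-\frac{\partial_l^2\partial_f^2|y|}{8\pi}=\frac{1-3\omega_l^2-3\omega_f^2+15\omega_l^2\omega_f^2}{8\pi|y|^3}.$$
Under the probability measure proportional to $\Theta\,d\omega$, the vector $(\omega_l^2)$ has the Dirichlet law with parameters $(1+b_l)/2$. Thus $\omega_l^2$ has mean $(1+b_l)/3$, and $\omega_l^2\omega_f^2$ has mean $(1+b_l)(1+b_f)/15$. The numerator therefore has mean $b_lb_f=\mu^2D_lD_f$. ∎

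## 4. Trial velocities and their flows

Let
$$h(t)=T^{-2/3}+T^{-3/2}\mathbf 1_{t\le T^2},\qquad\text{so that}\quad\int_0^Th\le2T^{1/3}.$$
Let $\mathcal U$ be the set of equivariant divergence-free $u\in C([0,T);C^1_{\rm loc})$ such that $\nabla u\to0$ at infinity and
$$\Big|\nabla u-\frac{D(\log\frac1z)}z\Big|\le\frac{\eta e^{-A\sqrt v}}z+h(t),\tag{U1}$$
$$[\nabla u]\le\Omega.\tag{U2}$$

Summing (U2) from infinity gives
$$|\nabla u|\lesssim\beta^2(z^{-1}+z^{\gamma^2-1}).\tag{4.1}$$
Thus $\mathcal U$ is closed and convex. By (U2), $\nabla u$ is uniformly bounded in $C^\alpha$ on compact time intervals.

The set $\mathcal U$ is nonempty. Let $0\le\zeta_0\le1$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Take
$$u=\tfrac13\operatorname{curl}((\mathsf Ax)\times x),\qquad \mathsf A=\zeta_0(\rho/\sqrt T)\,z^{-1}D(\log\tfrac1z).$$
Then $|\nabla u-\mathsf A|+[\nabla u]\le Cv/(\beta z)$, so $u\in\mathcal U$.

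Fix $u\in\mathcal U$. Since $u$ is odd, integration along a half circle gives, for any matrix $a$,
$$|u(x)-ax|\le2|x|\sup_{|y|=|x|}|\nabla u(y)-a|.\tag{4.2}$$
The matrices $a_R(t)=\nabla u(t,Re_1)$, $R\ge0$, are diagonal by equivariance.

Along a trajectory, let $H(t,t')$ be the derivative of the flow from time $t'$ to time $t$. Let $H_0$ be its value on the trajectory $X\equiv0$. This matrix is diagonal, and (U1) gives
$$H_0(t,t')=\exp\Big(\int_{s'}^sD^0+O(\eta s)\Big)\qquad(t'\le t).\tag{4.3}$$

A *pair at $(t,x)$* consists of the trajectories $X,Y$ that pass at time $t$ through $x\ne0$ and a point $y$ with $0<|x-y|\le|x|/2$. For a quantity $g$ defined on both trajectories at some time, put
$$\|g\|=\max(|g(X)|,|g(Y)|)+\frac{|g(X)-g(Y)|}{d(x,y)} .$$
This norm is submultiplicative, so it lets us estimate sizes and Hölder seminorms together.

**Lemma 3.** Every nonzero trajectory has a nonzero limit at time $T$. Consider a pair at $(t,x)$ with $t\le T$. Let $\xi$ be the level of $x$, let $t'\le t$, and put $\Lambda=\min(s,\xi)-\min(s',\xi)$.

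(a) The quantities $|X(t')|/|x|$, $|X(t')-Y(t')|/|x-y|$ and $|H(t,t')^{\pm1}|$ are all $e^{O(1+\Lambda)}$.

(b) Let $g$ be continuous with $[g]\le W$, where $W$ is one of the weights. At time $t'$,
$$\|g-g(t',|x|e_1)\|\lesssim e^{O(\eta)\Lambda}W(t',x).$$
If $s'\le\xi$, then also $\|g-g(t',0)\|\lesssim\beta e^{O(\eta)\Lambda}W(t',x)$.

(c) Let $R>0$ have level $\xi_R$, and put $\ell=|\log(|x|/R)|$. Then
$$\int_0^t\|\nabla u-a_R\|\,dt'\lesssim\frac{1+\ell}{\sqrt\beta},\qquad\int_0^te^{2\eta(\xi_R-s')_+}\|\nabla u-a_R\|\,dt'\lesssim\frac{e^{O(\eta)\ell}}{\sqrt\beta}.$$

*Proof.* By (U1) and (4.2), the level of a trajectory changes at a rate at most $C/(\beta z)+Ch$. Here we use $1/z\le h$ beyond $\bar R$.

Since $z\ge\tau$, the level changes by $O(1/\beta)$ per unit of $s$. So every nonzero trajectory enters the region $\rho\ge\tau$. From then on, a continuity argument gives $\int dt/z\le C$, and the level changes only by $O(1/\beta)$. This proves the first assertion.

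The same argument shows that $X(t')$ has level $\xi+O((1+\Lambda)/\beta)$, and that $z\asymp e^{-\min(s',\xi)}$ on both trajectories, with absolute constants. Integrating (U1) and (4.2) gives (a). For $X-Y$, join the two points by a path of length at most $C|X-Y|$ whose radius stays between $|X|$ and $|Y|$.

Part (b) follows from (a) by chaining through $O(1+\Lambda)$ annuli. Its second assertion also uses $\int_0^RW\,dR'/R'\lesssim\beta W(t',R)$, valid when $\rho(R)\le C\tau'$.

For (c), apply (b), and then chain from $|x|$ to $R$ through $O(1+\ell)$ radii $R'$. Their levels differ from $\xi_R$ by $O(\ell)$. For each of them, the definition of $\Omega$ gives
$$\int_0^Te^{O(\eta)(\xi_{R'}-s')_+}\Omega(t',R')\,dt'\lesssim\beta^{-1/2}.\qquad∎$$

For a diagonal $a(t)$, put $H_a=\exp\int a$ and $\mathcal J=\int\|\nabla u-a\|$, both over a given time interval. Duhamel's formula and Gronwall's inequality give
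$$\|H\|\le e^{\int\max_la_l}\,e^{\mathcal J},\qquad\|H-H_a\|\le e^{\int\max_la_l}\,(e^{\mathcal J}-1).\tag{4.4}$$
The inverses satisfy the same bounds with $\max_l(-a_l)$.

Take $a=a_0$ and $s''\le s'\le\min(s,\xi)$. Lemma 3(b) gives $\mathcal J\lesssim\beta e^{-\frac23\gamma(\xi-s')}$. Hence
$$
\begin{aligned}
\|H(t',t'')\|&\le e^{\kappa(s'-s'')+O(\eta s')},\\
\|(H-H_0)(t',t'')\|&\le e^{\kappa(s'-s'')+O(\eta s')}\,e^{-\frac23\gamma(\xi-s')}.
\end{aligned}\tag{4.5}
$$
For the inverses, replace $\kappa$ by $2\kappa$.

## 5. The stress that drives the singularity

For integers $j\ge\frac35\beta s_0$, put
$$R_j=e^{-j},\quad\xi_j=j/\beta,\quad\rho_j=e^{-\xi_j},\quad z_j=\tau+\rho_j,\quad v_j=\rho_j/z_j,\quad L_j(t)=\exp\int_t^Ta_{R_j}.$$
Group $0$ consists of the $j$ with $\xi_j<s_2/2$. Group $n\ge1$ consists of those with $s_{n+1}/2\le\xi_j<s_{n+2}/2$. In the latter case
$$16\gamma\xi_j\le s_n\le2\xi_j/M.\tag{5.1}$$
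Below, $n$ denotes the group of $j$, and $f=n-1$ is its fibre axis. We write $L_{j,f}$ for the $(f,f)$ entry of $L_j$.

Let $\Theta_j$ be the profile of Lemma 2 for $D(\xi_j)$. Let $0\le\psi\le1$ be smooth on $S^2$, even in each coordinate, and extended homogeneously of degree zero. It vanishes near the coordinate planes and equals $1$ outside a small neighbourhood of them. Fix $0\le\zeta\in C_c^\infty(0,1)$ with $\int\zeta^2=1$.

Let $\chi_j\ge0$ be constant along trajectories, with final value
$$\chi_j(T,y)^2=\frac1{\beta\rho_j}\,\zeta^2\!\Big(\log\frac{R_j}{|y|}\Big)\psi^2(y)\,\Theta_j(y).$$
The $\chi_j$ have disjoint supports, and the flow preserves the octants. We write all formulas for the part of $\chi_j$ in the positive octant, and tacitly add the seven reflected copies.

For $n\ge1$, put
$$k^*=e_{n-1}+e_n,\qquad p^*=e_{n-1}-e_n,\qquad\lambda_j=e^{j+C_0\xi_j},$$
where $C_0$ is a large absolute constant. Along a trajectory $X$, define
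$$\Phi_j=\lambda_jk^*\cdot X(t_n),\qquad B_j=\frac{H(t,t_n)p^*}{L_{j,f}(t_n)},$$
$$\Sigma_j=2e^{-rt}\cos^2\Phi_j\ \chi_j^2\,B_j\otimes B_j .$$
This stress is *active* for $s>2s_n$. We set it equal to zero at earlier times.

For group $0$ take $p^*=e_f$ and $\Phi_j=\pi/4$, and let $\Sigma_j$ be active from $t_0=0$. Finally put $\Sigma=\sum_j\Sigma_j$.

**Lemma 4.** If $\Sigma_j$ is active at time $t$, then for any pair at $(t,x)$,
$$\|L_{j,f}(t)B_j-e_f\|\lesssim\beta^{-1/2}e^{O(\eta)\ell},\qquad\ell=|\log(|x|/R_j)| .$$

*Proof.* Let $a=a_{R_j}$ and $\mathsf e(t,t')=\exp\int_{t'}^ta_f$. By (3.2) and (U1), after time $t_n$ we have $\max_la_l\le a_f+2\eta/z_j+2h$. Thus (4.4) and Lemma 3(c) give
$$\|H(t,t')\|\lesssim\mathsf e(t,t')\,e^{2\eta(\xi_j-s')_++\eta\ell}.$$
For $n\ge1$, the axis $e_n$ is compressed throughout $[s_n,2s_n]$. Afterwards it gains at most a factor $e^{O(\eta\xi_j)}$ relative to $e_f$. Therefore
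$$H_a(t',t_n)p^*=\mathsf e(t',t_n)\big(e_f+O(e^{-\min(s'-s_n,\,s_n)})\big).$$
For $n=0$ this holds with no error. Insert these bounds in
$$H(t,t_n)-H_a(t,t_n)=\int_{t_n}^tH(t,t')(\nabla u-a)H_a(t',t_n)\,dt',$$
and apply Lemma 3(c). ∎

**Proposition 5.** We have $|\Sigma|+[\nabla\mathcal S\Sigma]\lesssim W_1$. Moreover, $\mathcal S\Sigma$ satisfies (U1) with half of its right-hand side.

*Proof.* **Step 1: size and regularity.** Apply Lemma 3(a) from time $T$. On the support of $\chi_j(t)$ it gives
$$\ell\le C(1+\log(1/v_j)),\qquad z\asymp z_j,\qquad v\asymp v_j^{1+O(1/\beta)}.$$
It also gives $\|\chi_j^2\|\lesssim v_j^{-O(\eta)}/(\beta\rho_j)$. By (U1) and (3.2), $L_{j,f}^{-1}\le2v_j^{\kappa-\eta}$.

Write $\Sigma_j=U_j\otimes V_j$, where
$$U_j=e^{-rt}\chi_j^2B_j,\qquad V_j=2\cos^2\Phi_j\,B_j.$$
For a pair at $(t,x)$ that meets the support, and for any $y'\neq0$, Lemma 4 gives
$$\|U_j\|\,|V_j(y')|\lesssim\frac{v_j^{2\gamma-O(\eta)}}{\beta z_j}\,e^{O(\eta)|\log(|y'|/|x|)|}.\tag{5.2}$$
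In particular $|\Sigma|\lesssim W_1$.

The field $V_j$ is divergence free. Indeed, for $n\ge1$ it is the push-forward of $2\cos^2(\lambda_jk^*\cdot y)p^*$ by a volume-preserving map, and $k^*\cdot p^*=0$. For $n=0$ it is the push-forward of a constant field.

By (5.2), Lemma 1 therefore applies with $Q(y)=\sum_jU_j(x)\otimes V_j(y)$, summed over active $j$. It gives $[\nabla\mathcal S\Sigma]\lesssim W_1$, with no loss from the oscillation.

If $t\le T^2$ or $|x|\ge\bar R$, the second assertion follows from $|\nabla\mathcal S\Sigma|\lesssim1/z$ and the definition of $h$. Assume from now on that $t>T^2$ and $|x|<\bar R$.

**Step 2: reduction to a sum over shells.** Put
$$I_j=\int_0^{t/\mathrm{Re}}\!\!\int K(\theta,y)\,\Sigma_j(t-\mathrm{Re}\,\theta,y)\,dy\,d\theta .$$
By (5.2) and the bound on the support,
$$\sup_{t'\le t}|\Sigma_j(t',y)|\lesssim\frac{v_j^\gamma}{\beta z_j}\,e^{-\gamma|\log(|y|/R_j)|/C},$$
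with $v_j,z_j$ evaluated at $t$. Since $\int|K|\,d\theta\le C|y|^{-3}$, formula (2.1) yields
$$\Big|\nabla\mathcal S\Sigma(t,x)-\sum_{R_j>|x|,\ v_j\ge v_*}I_j\Big|\lesssim\frac{\beta^{-1}+v_*^\gamma}z.\tag{5.3}$$

**Step 3: one shell.** Suppose $v_j\ge v_*$. By (4.2) and Lemma 3(c), at radii comparable to $R_j$ the flow from $t$ to $T$ is $y\mapsto L_jy+o(1)R_j$. Together with Lemma 4 this gives
$$\Sigma_j(t,y)=2\cos^2\Phi_j\ \chi_j(T,L_jy)^2\,L_{j,f}^{-2}\,e_f\otimes e_f+\frac{o(1)}{\beta\rho_j},$$
where the error is supported at such radii.

In $I_j$, the range $\theta>R_j$ contributes $o(1)/(\beta\rho_j)$, because $|K|\le C\theta^{-5/2}$. For $\theta\le R_j$ we may replace $L_j(t-\mathrm{Re}\,\theta)$ by $L_j(t)$.

We may also replace $2\cos^2\Phi_j$ by $1$. For $n\ge1$, change variables to time $t_n$ and integrate $\cos2\Phi_j$ by parts. This gains a factor $e^{O(\xi_j)}/(\lambda_jR_j)$, which is $o(1)$ by the choice of $C_0$.

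Integrating in the radial variable, we obtain
$$
\beta\rho_jI_j=L_{j,f}^{-2}\,e^{-\mu\operatorname{tr}(D(\xi_j)\log L_j)}\int_{S^2}\bar K(\omega)[e_f\otimes e_f]\,\Theta_j(\omega)\,\psi^2(L_j\omega)\,d\omega+o(1).
$$
Since $v_j$ increases in time and $D$ varies slowly, (U1) gives
$$\log L_j=\big(D(\xi_j)+O(\eta e^{-A\sqrt{v_j}})\big)\log(1/v_j)+o(1).$$
By the definition of $\mu$, we have $2D_f+\mu\operatorname{tr}D^2=2$. Hence (3.3) gives
$$
I_j=\frac{\rho_j}{\beta z_j^2}\Big[D(\xi_j)+O\Big(\frac{\eta e^{-A\sqrt{v_j}}(1-v_j)+\epsilon_\psi(v_j)}{\sqrt{v_j}}\Big)+o(1)\Big].\tag{5.4}
$$
Here $\epsilon_\psi(v)$ is the supremum of $\int_{S^2}\Theta\,(1-\psi^2(L\omega))\,d\omega$ over all our profiles and all positive diagonal $L$ with $|\log L|\le1+2\log(1/v)$. It is nonincreasing in $v$, bounded by $C$, and tends to zero pointwise as $\psi\uparrow1$.

**Step 4: summation.** The sum in (5.3) is a Riemann sum with step $1/\beta$ in $\log\rho'$. The corresponding measure on $\rho'\ge\rho$ is
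$$\frac{d\rho'}{(\tau+\rho')^2}=\frac{dv'}{z(1-v)},\qquad v'=\frac{\rho'}{\tau+\rho'}\in[v,1],$$
which has mass $1/z$.

We have $|D(\log\frac1{\rho'})-D(\log\frac1z)|\le Cs_0^{-1/2}|\log(\rho'/z)|$. So the main term in (5.4) sums to
$$\frac{D(\log\frac1z)+O(v_*)+o(1)}z+O(T^{-3/5}).$$
The last error accounts for the absence of shells with $\rho'>T^{3/5}$, and is at most $h/2$.

The errors in (5.4) sum to at most
$$\frac Cz\Big(\eta\int_v^1\frac{e^{-A\sqrt{v'}}}{\sqrt{v'}}\,dv'+\int_0^1\frac{\epsilon_\psi(v')}{\sqrt{v'}}\,dv'+o(1)\Big).$$
The first integral is at most $(2/A)e^{-A\sqrt v}$. Choose $A\ge8C$, so that it contributes at most $\eta e^{-A\sqrt v}/(4z)$. Then choose $\psi,v_*,\beta,T$, in that order, so that the remaining errors, including (5.3), total at most $\eta e^{-A}/(4z)$. ∎

## 6. The initial stress and the waves it generates

The shells of the groups $n\ge1$ will not be present in the initial stress. We now choose ripples that produce them dynamically.

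### The background

Let $P_*=\max(I,\exp\int_0^{s_0}D^0)$, with the maximum taken entry by entry. Put
$$P(x)=I+\zeta_0\Big(\frac{|x|}{4(eT)^\beta}\Big)(P_*-I).$$
Thus $P\ge I$, and $P=P_*$ at levels $\xi\ge s_0-1$.

Along a trajectory, set $F_0=H(t,0)P(X(0))$. Set $F_b=H(t,b)$ for $0<b\le t$, and $F_b=0$ for $b>t$. The index $b$ is the time at which relaxation supplies fresh stress.

Let $\mathfrak m=\delta_0+re^{rb}\,db$. We regard $F=(F_b)$ as an operator $L^2(\mathfrak m;\mathbb R^3)\to\mathbb R^3$, so that $FF^T=\int F_bF_b^T\,d\mathfrak m$. Then $e^{-rt}FF^T$ solves the stress equation with initial value $P^2$.

Let $G$ be the value of $F$ at the origin. By (3.1) and (4.3),
$$|G|+\sup_b|G_b|\le e^{s/2-\gamma s+O(\eta s)}.\tag{6.1}$$

Fix $n\ge1$, and let $g(t)$ be the $(n,n)$ entry of $G_0(t)$. The axis $e_n$ is not compressed on $[s_{n-2},s_n]$, and $s_{n-2}=8\gamma s_n$. Hence (4.3) gives
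$$g(t_n)\ge e^{s_n/2-O(\gamma s_n)},\qquad g(t)\le e^{s/2-s_n}\quad(2s_n\le s\le s_{n+2}).\tag{6.2}$$

### The ripples

Put
$$k=H_0(t_n,t)k^*,\qquad p=H_0(t,t_n)p^*,\qquad\varrho=\frac1{|k||p|},\qquad q=e^{-rt}g^2\varrho^2 .$$
Then $k\cdot p=0$ and $k_np_n=-1$. The number $\varrho$ is at most either ratio of the $(n,n)$ and $(f,f)$ entries of $H_0(t,t_n)$. Therefore
$$\varrho\le e^{-3\kappa|s-s_n|+O(\eta s_n)}\ \text{ on }[s_{n-1},2s_n],\qquad\varrho\le e^{-s_n}\ \text{ for }s\le s_{n-1}.\tag{6.3}$$

Let $0\le\vartheta\le1$ be a fixed smooth function of $s/s_n$, supported in $(\frac14,2)$ and equal to $1$ on $[\frac12,\frac32]$. Restricting the integral to $s\in[s_n,s_n+1]$ gives
$$N_n:=\int\vartheta q\,dt\ge g(t_n)^2e^{-s_n-O(\eta s_n)}.\tag{6.4}$$

Call $b$ *early* if $s(b)\le s_n/4$. Write the restriction of $G(t_n)^Tk^*$ to early $b$ as $\Gamma_n\nu_n$, with $\Gamma_n>0$ and $\nu_n$ a unit vector of $L^2(\mathfrak m;\mathbb R^3)$. Then $\Gamma_n\ge g(t_n)$.

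For $j$ in group $n$, define
$$\phi_j=\frac{\sqrt2\,\chi_j}{N_n\Gamma_nL_{j,f}(t_n)}\cos\Phi_j .$$
This function is constant along trajectories. Let $\phi_j^*$ be the supremum of the coefficient of $\cos\Phi_j$. Since $L_{j,f}(t_n)\ge\frac12e^{(\kappa-\eta)(\xi_j-s_n)}$,
$$N_n\Gamma_n\phi_j^*\le e^{\xi_j/2-\kappa(\xi_j-s_n)+O(\eta\xi_j)}.\tag{6.5}$$
By (6.2), (6.4) and (5.1), for large $M$,
$$\phi_j^*\le e^{-\gamma\xi_j+O(\gamma s_n)}\le e^{-\frac{19}{20}\gamma\xi_j}.\tag{6.6}$$
Lemma 3(a) also gives $R_j|\nabla\phi_j|\le e^{O(\xi_j)}\phi_j^*$. Hence $[\phi_j]\le e^{O(\eta\xi_j)}\phi_j^*$.

The initial stress is
$$\sigma_0=P\Big(I+\sum_{n\ge1}\ \sum_{j\in\text{group }n}\phi_j(0)\,e_n\otimes e_n\Big)P+\sum_{j\in\text{group }0}\Sigma_j(0).\tag{6.7}$$
The $\phi_j$ are small and have disjoint supports, so $\sigma_0\ge\frac12I$. Interpolation gives $\|\phi_j(0)\|_{C^\alpha}\le Ce^{-\gamma j/(4\beta)}$, which is summable. The last sum in (6.7) is finite and $C^1$. Thus $\sigma_0-I\in C_c^\alpha$.

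### The waves

The leading stress of a ripple is
$$\Pi_j=\mathbf 1_{s\le2s_n}\,e^{-rt}g^2\phi_j\,e_n\otimes e_n .$$

**Lemma 6.** There are fields $w_j$ and $\mathcal E_j$ with $w_j=\mathcal S(\Pi_j-\mathcal E_j)$. They are supported where $s\le2s_n$ and $|\log(|x|/R_j)|\le C\xi_j$, and $w_j=0$ for $s\le s_n/4$. With
$$\mathcal E_j'=\nabla w_j-\vartheta q\phi_j\,p\otimes k,$$
they satisfy
$$|\mathcal E_j|+[\mathcal E_j]+|\mathcal E_j'|+[\mathcal E_j']\le\tau^{-1}e^{-\frac43\gamma\xi_j},\qquad|\nabla w_j|+[\nabla w_j]\le\tau^{-1}e^{-\frac9{10}\gamma\xi_j}.$$

*Proof.* Let $s\le2s_n$ and $\delta=e^{-\gamma\xi_j/2}$. We have $\nabla\Phi_j=\lambda_jH(t_n,t)^Tk^*$. The $n$-th component of $k$ shows that
$$|k|\ge e^{\kappa(s_n-s)-O(\gamma s_n)}\quad(s\le s_n),\qquad |k|\ge e^{2\kappa(s-s_n)-O(\gamma s_n)}\quad(s\ge s_n).$$
Trajectories in the stated region have level $(1+O(1/\beta))\xi_j$ until $s=2s_n$. So (4.5), its version for inverses, and (5.1) give
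$$|\nabla\Phi_j-\lambda_jk|\le\delta\lambda_j|k|.$$
For large $C_0$, the amplitude of $\phi_j$ has gradient at most $\delta\lambda_j|k|\phi_j^*$.

Put $\epsilon=1/(\lambda_j|k|)$ and $\hat k=k/|k|$. Choose a smooth radial $\varphi$, supported in the unit ball, with $\int\varphi(y)\cos y_1\,dy=1$. Set
$$Z(x)=-\epsilon^2\int\varphi(y)\,\phi_j(x-\epsilon y)\,dy.$$
On the ball of radius $\epsilon$ about $x$, the function $\phi_j$ is a plane wave of frequency $\lambda_jk$, up to $O(\delta\phi_j^*)$. Putting the derivatives on $\varphi$, we get
$$\nabla^2Z=\phi_j\,\hat k\otimes\hat k+O(\delta\phi_j^*).\tag{6.8}$$

Define
$$\Psi=\vartheta qZ\,(p\otimes k-k\otimes p),\qquad w_j=\operatorname{div}\Psi.$$
Then $\operatorname{div}w_j=0$, and (6.8) gives $\mathcal E_j'=O(\delta g^2\phi_j^*)$.

The vector $(e^{-rt}g^2e_n\otimes e_n+q\,p\otimes k)k$ lies in the plane of $k$ and $p$. By the definition of $q$, it is orthogonal to $p$. Hence there is a scalar $\wp_n(t)=O(g^2)$ such that
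$$Q=e^{-rt}g^2e_n\otimes e_n+q\,p\otimes k-\wp_nI$$
satisfies $Qk=0$. Put
$$\mathcal E_j=Q(\phi_j-\Delta Z)+Q\nabla^2Z+\mathcal E_j'-(1-\vartheta)q\phi_j\,p\otimes k-\mathrm{Re}\,\partial_t\Psi .$$
Since $\operatorname{div}(Q\,\Delta Z)=\operatorname{div}(Q\nabla^2Z)$, we obtain
$$\mathrm{Re}\,\partial_tw_j-\Delta w_j+\nabla(\wp_n\phi_j)=\operatorname{div}(\Pi_j-\mathcal E_j).$$

The first three terms of $\mathcal E_j$ are $O(\delta g^2\phi_j^*)$ by (6.8). So is the fourth, because (6.3) gives $\varrho\le\delta$ wherever $\vartheta\ne1$. Using $\partial_t\phi_j=-u\cdot\nabla\phi_j$, we find $|\partial_t\Psi|\le R_j^2e^{O(\xi_j)}\le e^{-j}$.

The supremum bounds now follow, with room to spare, from $g^2\le1/\tau$ and (6.6). The gradients of $\mathcal E_j$, $\mathcal E'_j$ and $\nabla w_j$ are at most $e^{O(\xi_j)}/|x|$. Interpolation therefore gives the seminorm bounds at the cost of a factor $e^{O(\eta\xi_j)}$. ∎

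Let $w,\Pi,\mathcal E$ be the sums over $j$. At each time only finitely many $w_j$ are nonzero, so $w$ vanishes near the origin. A pair of level $\xi$ meets the supports of only $O(\xi)$ of the fields in Lemma 6, and all of these have
$$\xi_j=(1+O(1/\beta))\,\xi.\tag{6.9}$$

## 7. The fixed point

For $u\in\mathcal U$, the solution of the stress equation with initial value (6.7) is
$$\sigma=e^{-rt}\Big(FF^T+\sum_j\phi_j\,(F_0e_n)^{\otimes2}\Big)+\sum_{j\in\text{group }0}\Sigma_j.\tag{7.1}$$
Define the remainder
$$\mathcal R[u]=\sigma-I-\Sigma-\Pi+\mathcal E-\mathrm{Re}\,u\otimes u .$$
By (U1), (4.1) and the bounds above, $\Sigma,\Pi,\mathcal E$ and $\mathcal R$ are dominated by a multiple of $\tau^{-C}(1+|x|)^{-2}$, uniformly in $u$. They therefore belong to $\mathcal H=L^2(e^{-1/\tau}dt\,dx)$.

Let $\mathcal C\subset\mathcal H$ be the closed convex set of equivariant matrix fields $\mathcal Q$ with $[\mathcal Q]\le W_2$ for almost every $t$. Summing from infinity shows that its elements satisfy
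$$|\mathcal Q|\lesssim\beta z^{\gamma^2-1}.\tag{7.2}$$
Let $\operatorname{pr}:\mathcal H\to\mathcal C$ be the nearest-point projection, and put
$$\mathcal Tu=\mathcal S\big(\Sigma+\operatorname{pr}\mathcal R[u]\big)+w .$$

**Lemma 7.** The map $\mathcal T$ has a fixed point in $\mathcal U$.

*Proof.* Proposition 5 and Lemma 1 give
$$[\nabla(\mathcal Tu-w)]\lesssim W_1+W_2.\tag{7.3}$$
For large $\beta$ the left side is thus at most $\Omega/2$. Lemma 6 and (6.9) give $[\nabla w]\le\Omega/2$. This proves (U2).

We also have $|\nabla\mathcal S\operatorname{pr}\mathcal R|\lesssim\beta z^{\gamma^2-1}$ and $|\nabla w|\le o(1)/z$. Their sum is $o(1)/z$ for $|x|\le\bar R$, and at most $h/2$ elsewhere. With Proposition 5, this proves (U1).

Next, $\mathcal Tu=\mathcal S(\Sigma+\operatorname{pr}\mathcal R+\Pi-\mathcal E)$, and the argument of $\mathcal S$ is uniformly bounded on compact time intervals. So the fields $\mathcal Tu$ are equicontinuous in time. By interpolation with the $C^{1,\alpha}$ bound, so are their gradients. Thus $\mathcal T(\mathcal U)$ is a relatively compact subset of $\mathcal U$.

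If $u_i\to u$ in $\mathcal U$, the flows and their derivatives converge locally uniformly. Away from the origin this holds up to time $T$, by Lemma 3. Hence $\Sigma,\Pi,\mathcal E,\mathcal R$ converge almost everywhere, and in $\mathcal H$ by domination. It follows that $\mathcal Tu_i\to\mathcal Tu$ as distributions, and in $\mathcal U$ by compactness.

The Schauder–Tychonoff theorem now applies. ∎

## 8. The projection is inactive

**Proposition 8.** If $u=\mathcal Tu$, then $\mathcal R[u]\in\mathcal C$.

*Proof.* Fix a pair at $(t,x)$, and let $\xi$ be the level of $x$. The main task is to show that the difference quotient of $\sigma-\Sigma-\Pi$ on this pair is $o(1)W_2(t,x)$.

In Steps 1–3 we assume $\xi\ge s_0$. We evaluate everything at the time $\hat t\le t$ with $\hat s=\min(s,\xi)$, and drop the hats. Put
$$\varepsilon=e^{-\gamma(\xi-s)-2\gamma^2\xi}.$$
Both trajectories start where $P=P_*$. Duhamel's formula therefore gives
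$$E:=F-G=\int_0^tH(t,t')(\nabla u-a_0)\,G(t')\,dt'.\tag{8.1}$$
Call a contribution to $E$ *negligible* if its norm is at most $e^{s/2+O(\eta s)}\varepsilon$. By (4.5) and (6.1),
$$\|H(t,t')\|\,|G(t')|\le e^{s/2+\gamma(s-s')-\gamma s'+O(\eta s)}.\tag{8.2}$$

**Step 1: the contribution of $u-w$ is negligible.** At a fixed point, (7.3) applies to $u-w$, whose gradient at the origin is $a_0$. By Lemma 3(b),
$$\tau'\|\nabla(u-w)-a_0\|\le e^{O(\eta s)}\Big(e^{-\frac32\gamma(\xi-s')}+e^{-(\gamma+\gamma^2)(\xi-s')-\gamma^2\xi}\Big).$$
The product of this bound and (8.2) is at most
$$e^{s/2-\gamma(\xi-s)+O(\eta s)}\big(e^{-\gamma\xi/2}+e^{-2\gamma^2\xi}\big).$$
Since $dt'=\tau'ds'$, the integral is negligible.

**Step 2: the waves create the wrinkles.** Only $O(\xi)$ indices $j$ matter, and they satisfy (6.9). By Lemma 6 and (8.2), the errors $\mathcal E_j'$ contribute at most
$$e^{s/2+\gamma s-\frac43\gamma\xi+O(\eta\xi)},$$
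which is negligible.

Now consider the main term $\vartheta q\phi_j\,p\otimes k$ of $\nabla w_j$. Its norm is at most $e^{O(\eta\xi)}\phi_j^*/\tau'$. The set of $b$ that are not early has $\mathfrak m$-measure at most $2re^{-s_n/4}$. That part of $G$ therefore gains a factor $e^{-s_n/9}\le e^{-\gamma\xi}$ in (8.2), and its contribution is negligible.

On early $b$, for $t'$ in the support of $\vartheta$, we have exactly $G(t')^Tk(t')=\Gamma_n\nu_n$. What remains of (8.1) is the sum of the terms
$$\mathcal W_j=\phi_j\Gamma_n\Big(\int_0^t\vartheta q\,H(t,t')p(t')\,dt'\Big)\otimes\nu_n.\tag{8.3}$$

On the support of $\vartheta$, both $g(t')/g(t_n)$ and $1/|k(t')|$ are at most $e^{\kappa(s'-s_n)+O(\eta s_n)}$. Also $q|p|\le g^2\varrho/|k|$. Thus (6.3) and (6.4) give
$$
\begin{aligned}
\int\vartheta q|p|\,e^{\kappa(s-s')}dt'
&\le g(t_n)^2e^{-s_n+\kappa(s-s_n)+O(\eta s_n)}\int_{\mathbb R}e^{2\gamma y-3\kappa|y|}\,dy\\
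&\le N_n\,e^{\kappa(s-s_n)+O(\eta s_n)}.
\end{aligned}\tag{8.4}
$$
With (4.5) and (6.5), this proves
$$\|\mathcal W_j\|\le e^{s/2-\gamma(\xi-s)+O(\eta\xi)}.\tag{8.5}$$

Suppose now that $s>2s_n$. The difference $H(t,t')p(t')-H(t,t_n)p^*$ equals
$$
\begin{cases}H(t,t_n)\,(H-H_0)(t_n,t')\,p(t'),&t'\le t_n,\\ H(t,t')\,(H_0-H)(t',t_n)\,p^*,&t'\ge t_n.\end{cases}
$$
On the support of $\vartheta$, (4.5) bounds its norm by $e^{-\gamma\xi/2}e^{\kappa(s-s')}|p(t')|$. In the second case we use $|p(t')|\ge e^{\kappa(s'-s_n)-O(\eta s_n)}$.

By (8.4), replacing $H(t,t')p(t')$ with $H(t,t_n)p^*$ in (8.3) makes a negligible error. For $s>2s_n$ we make this replacement. The definition of $\phi_j$ then gives
$$\mathcal W_j=\sqrt2\,\chi_j\cos\Phi_j\ B_j\otimes\nu_n,\qquad e^{-rt}\mathcal W_j\mathcal W_j^T=\Sigma_j.\tag{8.6}$$

We have shown that $E=\mathcal W+E'$, where $E'$ is negligible and $\mathcal W=\sum_j\mathcal W_j$ obeys (8.5). The $\mathcal W_j$ have disjoint supports. Each vanishes for $s\le s_n/4$, so (5.1) shows that $\mathcal W=0$ unless $s\ge3\gamma\xi$.

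**Step 3: the stress.** By (7.1) and (8.6),
$$
\begin{aligned}
e^{rt}(\sigma-\Sigma-\Pi)-GG^T={}&GE^T+EG^T+(EE^T-\mathcal W\mathcal W^T)+\sum_{j:\,s\le2s_n}\mathcal W_j\mathcal W_j^T\\
&+\sum_j\phi_j\big((F_0e_n)^{\otimes2}-g^2e_n^{\otimes2}\big)+\sum_{j:\,s>2s_n}\phi_jg^2e_n^{\otimes2}.
\end{aligned}
$$
Each term on the right has norm at most $e^{s+O(\eta s)}\varepsilon$, for the following reasons.

- For products containing $E'$, use $|G|+\|\mathcal W\|+\|E'\|\le e^{s/2+O(\eta s)}$.
- For $G\mathcal W^T$ and its transpose, use (6.1), (8.5) and $s\ge3\gamma\xi$.
- For the first sum, use (8.5) and $s\le2s_n\le5\xi/M$.
- For the second sum, use (6.6) and $\|F_0e_n-ge_n\|\le\|E\|$.
- For the last sum, use (6.2) and (5.1).

Hence
$$\|\sigma-\Sigma-\Pi-e^{-rt}GG^T\|\le e^{s+O(\eta s)}\varepsilon\qquad\text{at time }\hat t.\tag{8.7}$$

**Step 4: all levels.** We return to the original time $t$.

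If $\xi\ge s$, then $\hat t=t$ and $W_2(t,x)\asymp e^{s+\gamma^2s}\varepsilon$. The matrix $GG^T$ is the same on both trajectories. So (8.7) bounds the difference quotient by $o(1)W_2$.

If $s_0\le\xi<s$, then on $[\hat t,t]$ we have $\|H\|\lesssim1$, by (4.4) with $a=a_{|x|}$. On this interval $\Pi=0$ along the pair, and $\sigma-\Sigma$ solves the stress equation there. Thus (8.7) and (6.1) give
$$\|\sigma-\Sigma\|\le e^{\xi-2\gamma^2\xi+O(\eta\xi)}=o(1)W_2,$$
since $W_2\asymp e^{\xi-\gamma^2\xi}$.

If $\xi<s_0$, the pair meets no ripple. So $\sigma-\Sigma=e^{-rt}FF^T$, and again $\|H\|\lesssim1$. When $\xi\ge s_0-2$,
$$\|F\|^2\lesssim e^{(1-2\gamma)s_0}=o(1)W_2.$$
When $\xi<s_0-2$, the pair starts where $P=I$. Then (4.1) and (U2) give
$$\|\sigma-\Sigma-I\|\lesssim\int_0^t\|\nabla u\|\,dt'\lesssim\beta^2T^{1-\gamma^2}W_2 .$$

This proves $[\sigma-\Sigma-\Pi]=o(1)W_2$.

Lemma 6 and (6.9) give $[\mathcal E]=o(1)W_2$. Finally, (4.1) and (4.2) give
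$$\frac{[u\otimes u]}{W_2}\lesssim\beta^4|x|^2\big(\rho^{-1-\gamma^2}+\rho^{-1+\gamma^2}\big).$$
The right side is largest at $|x|=\bar R$, where it is $o(1)$. Therefore $[\mathcal R]\le W_2$. ∎

## 9. Proof of the theorem

Let $u$ be the fixed point. By Proposition 8 and Lemma 6,
$$u=\mathcal S(\Sigma+\mathcal R+\Pi-\mathcal E)=\mathcal S(\sigma-I-\mathrm{Re}\,u\otimes u).$$
So $(u,\sigma)$ solves (OB), with $u(0)=0$ and initial stress (6.7). The $C^\alpha$ bounds follow from (U2) and the transport formula for $\sigma$.

By (4.1), (7.2), Proposition 5 and the bounds of Section 6,
$$|\nabla u|+|\sigma-I|\lesssim\beta^2(z^{-1}+z^{\gamma^2-1}).$$
This proves assertion 2 and the $L^2$ bounds for $\nabla u$ and $\sigma-I$. By (4.2), $u$ is bounded and $u\otimes u\in L^\infty(0,T;L^2)$. The formula for $\mathcal S$ then gives $u\in L^\infty(0,T;L^2)$.

At the origin, (U1) gives
$$|\nabla u(t,0)|\ge\frac{2/3-\eta}{T-t}-h(t).$$

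For the stress, choose $j$ with $|\xi_j-s|\le1/\beta$. At time $t_n$ the amplitude $\chi_j$ is nearly constant over one wavelength. Hence some trajectory has $\cos^2\Phi_j=1$ and $\chi_j^2\gtrsim1/(\beta\tau)$. On it, Lemma 4 gives $|\Sigma|\gtrsim1/(\beta\tau)$, while (7.2) gives $|\sigma-\Sigma|\lesssim\beta\tau^{\gamma^2-1}$. This proves assertion 3.

It remains to treat $\mathrm{Re}=0$. The parameters and all pointwise and Hölder bounds above are independent of $\mathrm{Re}\in(0,1]$. On compact time intervals, $\sigma$ is also uniformly Lipschitz along trajectories. Along a sequence $\mathrm{Re}\to0$, therefore, $\sigma$ converges locally uniformly on $[0,T)\times\mathbb R^3$, and $u,\nabla u$ converge weak-$*$.

The limit solves (OB) with $\mathrm{Re}=0$ and inherits these bounds, including (U1) and the lower bound for $\|\sigma\|_{L^\infty}$. Its velocity is the Stokes velocity of $\sigma$, so $\nabla u$ is continuous and (U1) holds at the origin. ∎

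## References

1. C. Ai, M. Bei, Y. Wang, *Global solutions of the 3D inhomogeneous incompressible viscoelastic system without structure assumptions*, arXiv:2603.00957.
2. J. G. Oldroyd, *On the formulation of rheological equations of state*, Proc. Roy. Soc. London A 200 (1950).
3. P. Constantin, *Lagrangian–Eulerian methods for uniqueness in hydrodynamic systems*, arXiv:1408.0020.
4. J.-Y. Chemin, N. Masmoudi, *About lifespan of regular solutions of equations related to viscoelastic fluids*, SIAM J. Math. Anal. 33 (2001).
5. P. Constantin, W. Sun, *Remarks on Oldroyd-B and related complex fluid models*, arXiv:1009.0249.
6. P. Constantin, M. Kliegl, *Note on global regularity for two-dimensional Oldroyd-B fluids with diffusive stress*, Arch. Ration. Mech. Anal. 206 (2012).
7. P. Constantin, J. La, *Note on Lagrangian–Eulerian methods for uniqueness in hydrodynamic systems*, arXiv:1812.00039.
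8. D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$*, Ann. PDE (2025).
9. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
10. T. Elgindi, *Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$*, Ann. of Math. 194 (2021).
11. T. Elgindi, N. Masmoudi, *Ill-posedness results in critical spaces for some equations arising in hydrodynamics*, arXiv:1405.2478.
12. A. Kiselev, V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).
13. R. Kupferman, C. Mangoubi, E. Titi, *A Beale–Kato–Majda breakdown criterion for an Oldroyd-B fluid in the creeping flow regime*, arXiv:0709.1455.
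14. Z. Lei, C. Liu, Y. Zhou, *Global solutions for incompressible viscoelastic fluids*, Arch. Ration. Mech. Anal. 188 (2008).
15. Z. Lei, N. Masmoudi, Y. Zhou, *Remarks on the blowup criteria for Oldroyd models*, arXiv:0907.2745.
16. Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.
17. J. Li, Y. Yu, W. Zhu, *Ill-posedness issue on the Oldroyd-B model in the critical Besov spaces*, arXiv:2403.02001.
18. F.-H. Lin, C. Liu, P. Zhang, *On hydrodynamics of viscoelastic fluids*, Comm. Pure Appl. Math. 58 (2005).
19. OpenAI, *Finite time blowup for Navier–Stokes*, manuscript, September 2026.
20. *Recent AI constructions of Navier–Stokes singularities viewed in the light of classical vortex dynamics*, arXiv:2612.09131.
21. Y. Wang, Z. Xin, J. Yang, Y. Yuan, *Global well-posedness of incompressible viscoelastic flows with large velocity oscillations*, arXiv:2611.38907.
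22. L. Zhao, B. Guo, H. Huang, *Blow up solutions to a viscoelastic fluid system and a coupled Navier–Stokes/phase-field system in $\mathbb R^2$*, arXiv:1101.2817.
23. Y. Zhu, *Global small solutions of 3D incompressible Oldroyd-B model without damping mechanism*, J. Funct. Anal. 274 (2018).
24. Y. Zhu, *Global classical solutions of 3D compressible viscoelastic system near equilibrium*, arXiv:1809.04490.
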